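\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bbm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\id}{\mathbbm{1}}
\newcommand{\EqDef}{\stackrel{\mathrm{def}}{=}}
\newcommand{\SR}{\mathrm{SR}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\DL}{\mathrm{DL}}
\newcommand{\Step}{\mathrm{Step}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Eq}[1]{Eq.~(\ref{#1})}

\title{Entanglement area law for locally gapped\\ frustration-free spin systems in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a frustration-free Hamiltonian with finite-range interactions on a $D$-dimensional grid of qudits, whose restrictions to boxes have spectral gap at least $\gamma$. If the ground state is unique, we prove that the entanglement entropy of every region $A$ is $O(|\partial A|)$. This holds for every $D$, with no logarithmic or subpolynomial correction, and the prefactor is $\tilde O(\gamma^{-(D+2)/4})$. An area law also holds for the R\'enyi entropy of every positive order, which is known to be false for general gapped Hamiltonians when $D\ge2$. A degenerate ground space adds only the logarithm of its dimension to the bound. Earlier area laws for this class of systems were confined to $D\le2$. The proof is based on a noncommutative inclusion-exclusion formula for the powers of an approximate ground state projector (AGSP), with coefficients bounded uniformly in the power and in the system size. The same formula gives polynomial approximations of optimal degree to the ground space projector in every dimension.
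\end{abstract}

\section{Introduction}

A typical state of many spins has entanglement proportional to the volume of a region. The ground states of gapped local Hamiltonians are believed to be very different: the \emph{area law conjecture} asserts that their entanglement entropy is at most proportional to the boundary of the region \cite{ECP10}. This belief underlies the use of tensor networks to describe quantum matter.

Hastings \cite{Hastings07} proved the conjecture for spin chains, and the AGSP method of Refs.~\cite{ALV12,AKLV13} made the bound polynomial in the inverse gap. Anshu, Arad and Gosset carried that method to 2D frustration-free systems with a local gap. For a vertical cut of length $L$ they obtained the bound $\tilde O(L^{5/3})$ \cite{AAG19}, and later $L^{1+O((\log L)^{-1/5})}$ \cite{AAG22}. The second proof uses the fact that the boundary is one-dimensional, and the authors left higher dimensions as an open question.

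Two recent works concern Hamiltonians that may be frustrated and have only a global gap. A preprint of OpenAI \cite{OpenAI26} establishes an area law for the von Neumann entropy in two dimensions. Kuwahara \cite{Kuwahara26} shows that R\'enyi entropies of order $\alpha<1$ can obey a volume law in every dimension $D\ge2$. For locally gapped frustration-free systems, these results leave two questions. Does an area law hold in three or more dimensions? Does it hold, without corrections, for R\'enyi entropies of order below one? We answer both in the affirmative.

We place a qudit of dimension $d\ge2$ at each site of the grid $\Lambda=[L_1]\times\cdots\times[L_D]$, where $[L]=\{1,\ldots,L\}$. Distances and diameters are measured in the maximum norm $|\cdot|$. Fix an integer $R\ge1$, and define the \emph{ball} of $x$ to be the set of sites of $\Lambda$ within distance $R$ of $x$. The Hamiltonian is
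\begin{align}
H=\sum_{x\in\Lambda}P_x, \label{eq:H}
\end{align}
where $P_x$ is a projector, possibly zero, that acts on the ball of $x$. For $U\subseteq\Lambda$, let $H_U=\sum_{x\in U}P_x$ and let $\Pi_U$ project onto the kernel of $H_U$. We assume that $H$ is \emph{frustration-free}, which means that $\Pi\EqDef\Pi_\Lambda$ is nonzero. Its rank $n_0$ is the dimension of the ground space.

A \emph{box} is a product of intervals. We say that $H$ has \emph{local gap} $\gamma\in(0,1]$ if
\begin{align}
H_B\ge\gamma(\id-\Pi_B)\qquad\text{for every box }B\subseteq\Lambda. \label{eq:gap}
\end{align}
This is implied by the hypothesis of Ref.~\cite{AAG19}, which is stated for all contiguous sets. Interactions $0\le h_x\le\id$ that are not projectors are also covered, since replacing $h_x$ by the projector onto its range preserves all kernels and \Eq{eq:gap}.

For $A\subseteq\Lambda$, let $\partial A$ be the set of nearest-neighbor edges joining $A$ to $\Lambda\setminus A$. If $\rho_A$ is the reduced state on $A$, the R\'enyi entanglement entropies are
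\begin{align*}
S_\alpha(\rho_A)=\frac{1}{1-\alpha}\log\Tr(\rho_A^\alpha)\quad(0<\alpha<1),\qquad S_1(\rho_A)=-\Tr(\rho_A\log\rho_A).
\end{align*}
They are nonincreasing in $\alpha$. Logarithms are to base $2$. Throughout, the constant $C$ and the constants hidden in $O(\cdot)$ depend only on $D$ and $R$.

\begin{theorem}[\textbf{Area law in every dimension}]\label{thm:main}
Let $H$ be a frustration-free Hamiltonian \Eq{eq:H} with local gap $\gamma$. Let $\alpha\in(0,1]$, and set
\begin{align*}
\xi\EqDef\frac{1}{\alpha\sqrt\gamma},\qquad v\EqDef\prod_{k=1}^D\min\{L_k,\xi\}\le\xi^D.
\end{align*}
Then for every pure ground state and every $A\subseteq\Lambda$,
\begin{align}
S_\alpha(\rho_A)\le\log n_0+C\,|\partial A|\;\xi\sqrt v\,\log^2(d\xi). \label{eq:main}
\end{align}
It suffices that \Eq{eq:gap} holds for boxes whose sides are at most $C\xi$.
\end{theorem}

In particular, a unique ground state has von Neumann entropy at most
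\begin{align*}
C\,|\partial A|\,\gamma^{-(D+2)/4}\log^2(d/\gamma).
\end{align*}
For $D\ge3$ we know of no earlier area law for this class of Hamiltonians.

For $D=2$ and a vertical cut of length $L$, Theorem~\ref{thm:main} replaces the bound $CL^{5/3}\gamma^{-5/6}\log^{7/3}(dL/\gamma)$ of Ref.~\cite{AAG19} by
\begin{align*}
C\min\big\{L\gamma^{-1},\;L^{3/2}\gamma^{-3/4}\big\}\log^2(d/\gamma).
\end{align*}
It removes the factor $L^{o(1)}$ from Ref.~\cite{AAG22} and allows regions of any shape. It does not contain the theorem of Ref.~\cite{OpenAI26}, whose hypotheses are weaker. That theorem concerns $D=2$ and $\alpha=1$, however, and by Ref.~\cite{Kuwahara26} our conclusion for $\alpha<1$ is false under its hypotheses.

For $D=1$ we recover the scaling $\tilde O(\gamma^{-3/4})$ recently proved in Ref.~\cite{ABHHT26}. The optimal exponent for chains is believed to be $1/2$, and we do not claim that our dependence on $\gamma$ is optimal in any dimension.

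The last sentence of the theorem is a finite-size criterion. If, for one fixed $\ell\ge C$, all boxes with sides at most $\ell$ have gap at least $C^2/\ell^2$, then the von Neumann entropy obeys an area law. This is the same inverse-square scaling as in the local gap thresholds of Refs.~\cite{GM16,Anshu20}.

Our second result concerns the degree needed to approximate $\Pi$ by a polynomial in the interaction terms.

\begin{theorem}[\textbf{Optimal polynomial approximation}]\label{thm:degree}
Let $H$ be a frustration-free Hamiltonian \Eq{eq:H} on $N=|\Lambda|$ sites with local gap $\gamma$, and let $0<\delta\le1/2$. There is a noncommutative polynomial in $\{P_x\}$ that is within $\delta$ of $\Pi$ in operator norm and has degree
\begin{align*}
O\left(\sqrt{\frac{N\log(1/\delta)}{\gamma}}+\frac{\log(1/\delta)}{\gamma^{(D+2)/4}}\right).
\end{align*}
\end{theorem}

For constant $\gamma$ and $2^{-N}\le\delta\le1/3$, the degree is $O(\sqrt{N\log(1/\delta)})$. This is optimal already for single-qubit projectors, where it is the approximate degree of the AND function \cite{BCWZ99}. Ref.~\cite{AAG22} obtained this trade-off in one dimension, for degrees up to $N^{1-c}$ with $c>0$ fixed. It also proposed optimal approximations of linear degree as a route to area laws in higher dimensions, and our work carries out a version of that proposal.

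The main new ingredient is the expansion in Theorem~\ref{thm:expansion}. It is similar in spirit to the finite-size conditions for analyticity and cluster expansions in classical statistical mechanics \cite{DS87,OP90}. We combine it with several known tools: the coarse-grained detectability lemma operator \cite{AALV09,ALV12,AAV16}, the series behind the robust polynomial method \cite{Sherstov12,AAG19,AAG22}, and the averaging of Schmidt rank over many cuts \cite{ALV12,AKLV13}.

Section~\ref{sec:poly} collects the polynomial approximations we need. Section~\ref{sec:agsp} defines the AGSP and outlines the proof. Section~\ref{sec:expansion} proves the expansion, and Section~\ref{sec:schmidt} bounds the Schmidt rank of its terms. Theorems~\ref{thm:main} and~\ref{thm:degree} are proved in Sections~\ref{sec:area} and~\ref{sec:degree}.

\section{Polynomials}\label{sec:poly}

We use the following consequence of the growth of Chebyshev polynomials.

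\begin{fact}[\textbf{Step polynomial}, Lemma 4.1 of Ref.~\cite{AKLV13}]\label{fact:step}
Given an integer $f\ge1$ and $\eta\in(0,1)$, some real polynomial $\Step_{f,\eta}$ of degree $f$ satisfies $\Step_{f,\eta}(0)=1$ and $|\Step_{f,\eta}(x)|\le2e^{-2f\sqrt\eta}$ for all $x\in[\eta,1]$.
\end{fact}

Applying this polynomial to the detectability lemma operator shows that $\Pi_B$ has an approximate light cone of radius about $\gamma^{-1/2}$, an idea due to Gosset and Huang \cite{GH16}. Let $\chi\EqDef(2R+1)^D$ and $g\EqDef(4R+1)^D$. For $\epsilon\in(0,1)$ define
\begin{align}
r\EqDef4R\chi\left\lceil\sqrt{(g^2+1)/\gamma}\;\ln(2/\epsilon)\right\rceil. \label{eq:r}
\end{align}
For $U\subseteq\Lambda$ let $U^-\EqDef\{x\in\Lambda:\dist(x,\Lambda\setminus U)>r\}$. The distance to the empty set is infinite.

\begin{lemma}\label{lem:light}
Let $B$ be a box satisfying \Eq{eq:gap}.
\begin{enumerate}
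\item[(a)] For every $U\subseteq\Lambda$ we have $\|(\id-\Pi_{U^-})\Pi_B\Pi_U\|\le\epsilon$.
\item[(b)] If $B=U'\cup U$ and $\dist(U'\setminus U,\,U\setminus U')>r$, then $\|\Pi_{U'}\Pi_U-\Pi_B\|\le\epsilon$.
\end{enumerate}
\end{lemma}

Part (a) says that $\Pi_B$ is unlikely to violate a constraint far from those already violated. Part (b) is a form of the martingale condition \cite{KL18}. Both are proved in Appendix~\ref{app:light}.

\section{Approximate Ground State Projector}\label{sec:agsp}

We first fix some constants that depend only on $D$:
\begin{gather}
q=6^D,\qquad m=5q+2,\qquad\nu=(2m+1)^D,\qquad m'=q(2m+1)+5m+1,\nonumber\\
\lambda=16^{(2m'+1)^D},\qquad c_1=9(\nu+1)6^{\nu+1},\qquad\theta=\frac{1}{2\cdot3^\nu c_1\lambda}. \label{eq:constants}
\end{gather}
The construction has two parameters. The first is an exponent $p\in(0,1]$. We set $\epsilon=\theta^{1/p}$, so that \Eq{eq:r} gives $r=O(1/(p\sqrt\gamma))$. The second is an integer coarse-graining length $b\ge\nu r$. Note that $b>2R$.

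Divide $\Lambda$ into \emph{cells} of side $b$. They are indexed by $j\in\cC\EqDef\prod_k[\lceil L_k/b\rceil]$, and cell $j$ consists of the sites with $\lceil x_k/b\rceil=j_k$ for all $k$. Distances between cells refer to their indices. Let $B_t(j)\subseteq\Lambda$ be the box formed by the cells $i\in\cC$ with $|i-j|\le t$. A \emph{patch} is a box in $\Lambda$ whose sides are at most $(2m+1)b$. We shall use \Eq{eq:gap} only for patches.

An operator \emph{belongs to} $U$ if it is in the algebra generated by $\id$ and $\{P_x\}_{x\in U}$. Sites in cells at distance at least $2$ are more than $b$ apart, and so their balls are disjoint. Hence
\begin{align}
\text{operators belonging to $B_t(i)$ and $B_{t'}(i')$ commute if }|i-i'|\ge t+t'+2. \label{eq:commute}
\end{align}

To each cell we attach a \emph{gate}, a \emph{small flag} and a \emph{large flag}:
\begin{align*}
G_j\EqDef\Pi_{B_2(j)},\qquad F_j\EqDef\id-\Pi_{B_1(j)},\qquad\Phi_j\EqDef\id-\Pi_{B_m(j)}.
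\end{align*}
A flag tests for a violated constraint near its cell. Give each cell a color $c(j)\in[q]$ according to its coordinates modulo $6$. By \Eq{eq:commute}, gates of the same color commute. Our AGSP is
\begin{align}
\boxed{\;K\EqDef\Big(\prod_{c(j)=1}G_j\Big)\Big(\prod_{c(j)=2}G_j\Big)\cdots\Big(\prod_{c(j)=q}G_j\Big).\;} \label{eq:K}
\end{align}
All products of gates below are ordered in this way, with colors increasing from left to right.

Clearly $K\Pi=\Pi K=\Pi$. A product of projectors preserves the norm of a vector only if each projector fixes the vector, and a vector fixed by all gates is a ground state. Since the Hilbert space is finite-dimensional, $\|K-\Pi\|<1$, and therefore
\begin{align}
\lim_{T\to\infty}K^T=\Pi. \label{eq:limit}
\end{align}
We will not need a rate of convergence.

We measure the cost of an operator by expanding it in products of local polynomials. Define
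\begin{align}
V\EqDef\prod_{k=1}^D\min\{L_k,(2m+1)b\},\qquad f\EqDef r\big\lceil\sqrt{2V}\big\rceil, \label{eq:f}
\end{align}
so that every patch has at most $V$ sites. A \emph{letter} is an operator $u(H_B)$, where $B$ is a patch and $u$ is a polynomial of degree at most $f$. A \emph{word of length} $\ell\ge0$ is a scalar multiple of a product of $\ell$ letters. The \emph{weight} of an operator $O$ is
\begin{align}
\wt(O)\EqDef\inf\Big\{\sum_a2^{\ell_a}\|W_a\|^p\;:\;O=\sum_aW_a,\ \text{$W_a$ a word of length $\ell_a$}\Big\}. \label{eq:wt}
\end{align}
Countable sums are allowed. Since $p\le1$, a decomposition of finite cost converges absolutely. The definition gives $\wt(\id)=1$ and, for operators of finite weight,
\begin{align}
\|O\|^p\le\wt(O),\qquad\wt(OO')\le\wt(O)\,\wt(O'),\qquad\wt\Big(\sum_aO_a\Big)\le\sum_a\wt(O_a). \label{eq:rules}
\end{align}
The next lemma shows that a short product of projectors with small norm also has small weight.

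\begin{lemma}\label{lem:weight}
Let $W$ be a product of $s\ge1$ factors, each of the form $\Pi_B$ or $\id-\Pi_B$ for some patch $B$. Then $\wt(W)\le3^s$. If in addition $s\le\nu+1$ and $\|W\|\le\nu\epsilon$, then $\wt(W)\le c_1\theta$.
\end{lemma}

\begin{proof}
The letter $\widehat\Pi_B\EqDef\Step_{f,\gamma/(2V)}(H_B/(2V))$ is the identity on the kernel of $H_B$. By Fact~\ref{fact:step}, its norm on the orthogonal complement is at most $2e^{-2r\sqrt\gamma}\le\epsilon$. As in Ref.~\cite{AAG22}, we telescope its powers:
\begin{align*}
\Pi_B-\widehat\Pi_B=\sum_{t\ge1}\widehat\Pi_B^{\,t}\,(\widehat\Pi_B-\id).
\end{align*}
The $t$th term is a word of length $t+1$ and norm at most $2\epsilon^t$. Thus
\begin{align*}
\wt(\Pi_B-\widehat\Pi_B)\le\sum_{t\ge1}2^{t+2}\theta^t\le16\theta.
\end{align*}
The letters $\widehat\Pi_B$ and $\id-\widehat\Pi_B$ have weight at most $2(1+\epsilon)^p\le2+2\theta$. Hence $\Pi_B$ and $\id-\Pi_B$ have weight at most $2+18\theta\le3$, which gives the first claim.

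Let $\widehat W$ be the word of length $s$ obtained from $W$ by replacing each $\Pi_B$ by $\widehat\Pi_B$. Making the replacements one at a time gives $\wt(W-\widehat W)\le16s3^{s-1}\theta$. By \Eq{eq:rules}, $\|\widehat W\|^p\le\|W\|^p+\wt(W-\widehat W)$. Under the additional assumptions, therefore,
\begin{align*}
\wt(W)\le2^s\|W\|^p+(2^s+1)\,\wt(W-\widehat W)\le2^s\nu\theta+8s6^s\theta\le c_1\theta.
\end{align*}
\end{proof}

\subsection*{Overview of the proof of Theorem~\ref{thm:main}}

When the $P_x$ commute, inclusion-exclusion gives $\Pi=\sum_X(-1)^{|X|}\prod_{x\in X}P_x$. If we apply this formula to a state that satisfies all constraints except those crossing $\partial A$, only the sets $X$ along the boundary contribute. The resulting operator has Schmidt rank $2^{O(|\partial A|\log d)}$.

In Section~\ref{sec:expansion} we prove a substitute for noncommuting terms:
\begin{align*}
K^T=\sum_XO_X\prod_{j\in X}\Phi_j,\qquad\wt(O_X)\le\lambda^{|X|}\quad\text{for all }T.
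\end{align*}
The proof is an induction on $T$. When one more factor $K$ is multiplied on the right, each existing flag meets gates that have just enforced the constraints it tests. This gives a small factor, which cancels the factor $\lambda$ that the flag had accumulated. New flags also appear, but each costs only a constant that depends on $D$. We never build the approximation along the boundary, and so the dimension of the boundary plays no role.

In Section~\ref{sec:schmidt} we show that a word of length $\ell$ has Schmidt rank at most $2^\ell\Gamma_A$, where $\log\Gamma_A$ is proportional to $|\partial A|$. The factor $2^\ell$ is already included in the weight. Together, these facts bound the sum of the $p$th powers of the Schmidt coefficients of $\Pi\phi$ for every product state $\phi$. In Section~\ref{sec:area} we show that such a bound, for $p<1$, controls the R\'enyi entropy of every ground state.

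\section{Expansion of the AGSP}\label{sec:expansion}

Call $X\subseteq\cC$ \emph{sparse} if distinct elements of $X$ are at distance at least $4m+2$. For such a set, let $\Phi_X\EqDef\prod_{j\in X}\Phi_j$. The factors commute, and $\Phi_\emptyset=\id$.

\begin{theorem}[\textbf{Noncommutative inclusion-exclusion}]\label{thm:expansion}
For every integer $T\ge0$ there are operators $O_X$ such that
\begin{align*}
K^T=\sum_{X\ \mathrm{sparse}}O_X\Phi_X\qquad\text{and}\qquad\wt(O_X)\le\lambda^{|X|}.
\end{align*}
\end{theorem}

We need two local lemmas. The first turns a small flag into a large flag and gains a small factor. The second turns a large flag back into small flags at bounded cost.

Define the \emph{cone} of a cell $i$, and an associated operator, by
\begin{align*}
\mathrm{Cone}(i)\EqDef\{j\in\cC:|j-i|\le5c(j)\},\qquad E_i\EqDef F_i\prod_{j\in\mathrm{Cone}(i)}G_j.
\end{align*}
The cone contains $i$ and has at most $\nu$ elements.

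\begin{lemma}\label{lem:cone}
The operator $E_i$ belongs to $B_m(i)$ and satisfies $E_i=E_i\Phi_i$ and $\wt(E_i)\le c_1\theta$.
\end{lemma}

\begin{proof}
Since $m=5q+2$, we have $B_2(j)\subseteq B_m(i)$ for all $j\in\mathrm{Cone}(i)$. So $E_i$ belongs to $B_m(i)$. Also $E_i\Pi_{B_m(i)}=F_i\Pi_{B_m(i)}=0$, which means $E_i=E_i\Phi_i$.

By Lemma~\ref{lem:weight}, it remains to prove $\|E_i\|\le\nu\epsilon$. Write $E_i=F_i\,G^{(s)}\cdots G^{(1)}G_i\,G'$, where $G^{(1)},\ldots,G^{(s)}$ are gates, $s\le\nu$, and $G'$ is the product of the gates to the right of $G_i$. Define
\begin{align*}
U_0=B_2(i),\qquad U_t=U_{t-1}^-,\qquad e_t=\big\|(\id-\Pi_{U_t})\,G^{(t)}\cdots G^{(1)}G_i\big\|.
\end{align*}
Then $e_0=0$. Insert $\id=\Pi_{U_{t-1}}+(\id-\Pi_{U_{t-1}})$ immediately to the right of $G^{(t)}$. Lemma~\ref{lem:light}(a) then gives $e_t\le\epsilon+e_{t-1}$, and so $e_s\le\nu\epsilon$.

The set $U_s$ contains every site at distance greater than $sr$ from $\Lambda\setminus B_2(i)$. Since $sr\le b$, it contains $B_1(i)$. Thus $F_i=F_i(\id-\Pi_{U_s})$, and $\|E_i\|\le e_s\le\nu\epsilon$.
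\end{proof}

\begin{lemma}\label{lem:divide}
For every cell $j$ there are operators $Q_{ji}$ belonging to $B_m(j)$ such that
\begin{align*}
\Phi_j=\sum_{i\in\cC:\,|i-j|<m}Q_{ji}F_i\qquad\text{and}\qquad\wt(Q_{ji})\le2\cdot3^\nu.
\end{align*}
\end{lemma}

\begin{proof}
Let $\cI_0=\{i\in\cC:|i-j|<m\}$, so that $|\cI_0|<\nu$. For a nonempty box of cells $\cI\subseteq\cI_0$, the set $B(\cI)=\bigcup_{i\in\cI}B_1(i)$ is a patch. Let $J(\cI)=\prod_{i\in\cI}(\id-F_i)$, with the factors in lexicographic order. We claim that
\begin{align}
\|J(\cI)-\Pi_{B(\cI)}\|\le(|\cI|-1)\,\epsilon. \label{eq:merge}
\end{align}
This is immediate if $|\cI|=1$. Otherwise, cut $\cI$ into two nonempty boxes $\cI_1,\cI_2$ along its first nonconstant coordinate, so that $J(\cI)=J(\cI_1)J(\cI_2)$. The boxes $B(\cI_1)$ and $B(\cI_2)$ have union $B(\cI)$ and overlap in two layers of cells. Their set differences are therefore more than $b\ge r$ apart, and Lemma~\ref{lem:light}(b) gives $\|\Pi_{B(\cI_1)}\Pi_{B(\cI_2)}-\Pi_{B(\cI)}\|\le\epsilon$. All the operators involved are contractions, so \Eq{eq:merge} follows by induction.

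Let $J=J(\cI_0)$ and note that $B(\cI_0)=B_m(j)$. The operator
\begin{align*}
\Xi\EqDef J\Phi_j=\Phi_jJ=J-\Pi_{B_m(j)}
\end{align*}
has norm at most $\nu\epsilon$. By Lemma~\ref{lem:weight}, $\wt(\Xi)\le c_1\theta\le1/2$. Since $\Phi_j(\id-J)=(\id-\Xi)\Phi_j$, we have
\begin{align*}
\Phi_j=\sum_{t\ge0}\Xi^t\,\Phi_j(\id-J).
\end{align*}
Finally, $\id-J=\sum_{i\in\cI_0}J_{<i}F_i$, where $J_{<i}$ is the product of the factors of $J$ to the left of $\id-F_i$. We may therefore take $Q_{ji}=\sum_{t\ge0}\Xi^t\,\Phi_jJ_{<i}$. Its weight is at most $2\cdot3^\nu$ by \Eq{eq:rules} and Lemma~\ref{lem:weight}.
\end{proof}

We can now describe the effect of one application of $K$.

\begin{lemma}\label{lem:step}
There are operators $M_{X,X'}$, indexed by pairs of sparse sets, such that
\begin{align}
\Phi_XK=\sum_{X'}M_{X,X'}\Phi_{X'}\quad\text{for all }X,\qquad\sum_X\lambda^{|X|}\,\wt(M_{X,X'})\le\lambda^{|X'|}\quad\text{for all }X'. \label{eq:step}
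\end{align}
\end{lemma}

\begin{proof}
\emph{Expanding the product.} Fix a sparse set $X$ and apply Lemma~\ref{lem:divide} to each $j\in X$. Operators associated with different $j$ commute, so
\begin{align*}
\Phi_X=\sum_IQ_{X,I}\prod_{i\in I}F_i,\qquad\wt(Q_{X,I})\le(2\cdot3^\nu)^{|X|}.
\end{align*}
Here $I$ ranges over the sets $\{i_j:j\in X\}$ with $|i_j-j|<m$, and $Q_{X,I}=\prod_{j\in X}Q_{ji_j}$. For distinct $j,j'\in X$, the cells $i_j$ and $i_{j'}$ are more than $2m+2$ apart. Thus $|I|=|X|$, the cones of the elements of $I$ are disjoint, and the flag and gates of one cone commute with those of any other.

Let $\mathrm{Out}(I)$ be the set of cells that lie in none of these cones. If $y\in\mathrm{Out}(I)$, then $|y-i|\ge5c(y)+1$ for all $i\in I$. Hence $y$ is at distance at least $6$ from every $i\in I$, and from every cell of a cone whose color is smaller than $c(y)$. By \Eq{eq:commute}, $G_y$ commutes with all flags and cone gates that stand to its left in $(\prod_{i\in I}F_i)K$. Moving these gates $G_y$ to the left, in order of increasing color, gives
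\begin{align*}
\Big(\prod_{i\in I}F_i\Big)K=\Big(\prod_{y\in\mathrm{Out}(I)}G_y\Big)\prod_{i\in I}E_i.
\end{align*}
Now substitute $G_y=\id+(G_y-\id)$ for $y\in\mathrm{Out}(I)$ and expand, keeping the order of the factors:
\begin{align}
\Phi_XK=\sum_I\sum_{Y\subseteq\mathrm{Out}(I)}M_{X,I,Y},\qquad M_{X,I,Y}\EqDef Q_{X,I}\prod_{y\in Y}(G_y-\id)\prod_{i\in I}E_i. \label{eq:terms}
\end{align}
Lemmas~\ref{lem:weight} and~\ref{lem:cone} and the choice of $\theta$ in \Eq{eq:constants} give
\begin{align}
\wt(M_{X,I,Y})\le(2\cdot3^\nu c_1\theta)^{|X|}\,3^{|Y|}=\lambda^{-|X|}\,3^{|Y|}. \label{eq:termwt}
\end{align}

\emph{Choosing the new flags.} Fix one term of \Eq{eq:terms}. The sets $I$ and $Y$ are disjoint. To each $y\in Y$ assign the factor $\Delta_y=G_y-\id$ and the level $c(y)$. To each $y\in I$ assign the factor $\Delta_y=E_y$ and the level $q+1$. In both cases $\Delta_y$ belongs to $B_m(y)$ and satisfies $\Delta_y=\Delta_y\Phi_y$. These factors appear in $M_{X,I,Y}$ in order of increasing level, and factors of equal level commute.

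Call $y\in I\cup Y$ \emph{exposed} if no element of $I\cup Y$ of higher level is within distance $2m+1$ of it. In that case $\Delta_y$ commutes with every factor to its right, and so
\begin{align*}
M_{X,I,Y}=M_{X,I,Y}\,\Phi_y.
\end{align*}
Choose a maximal sparse subset $X'=X'(I,Y)$ of the exposed cells. Applying the last identity once for each element of $X'$ gives $M_{X,I,Y}=M_{X,I,Y}\Phi_{X'}$. We define $M_{X,X'}$ to be the sum of the terms of \Eq{eq:terms} with $X'(I,Y)=X'$. This proves the identity in \Eq{eq:step}.

\emph{Counting.} From an element of $I\cup Y$ that is not exposed, we can move a distance at most $2m+1$ to an element of higher level. After at most $q$ such moves we reach an exposed cell. By maximality, every exposed cell is within distance $4m+1$ of $X'$. Every element of $X$ is within distance $m$ of $I$. Consequently $X$, $I$ and $Y$ are all subsets of
\begin{align*}
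\Omega\EqDef\{j\in\cC:\dist(j,X')\le m'\},\qquad|\Omega|\le(2m'+1)^D|X'|.
\end{align*}
This includes the case $X'=\emptyset$, which forces $X=I=Y=\emptyset$. For fixed $X'$, \Eq{eq:termwt} now gives
\begin{align*}
\sum_X\lambda^{|X|}\,\wt(M_{X,X'})\le\sum_{X,I,Y\subseteq\Omega}3^{|Y|}=16^{|\Omega|}\le\lambda^{|X'|}.
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
For $T=0$ take $O_\emptyset=\id$ and all other $O_X=0$. Given the expansion of $K^T$, Lemma~\ref{lem:step} yields
\begin{align*}
K^{T+1}=\sum_XO_X\Phi_XK=\sum_{X'}\Big(\sum_XO_XM_{X,X'}\Big)\Phi_{X'}.
\end{align*}
By Eqs.~(\ref{eq:rules},~\ref{eq:step}), the operator in parentheses has weight at most $\lambda^{|X'|}$.
\end{proof}

\begin{corollary}\label{cor:repair}
Let $U\subseteq\Lambda$, and let $n(U)$ be the number of cells $j$ with $B_m(j)\not\subseteq U$. For every $T\ge0$ there is an operator $O$ such that
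\begin{align*}
K^T\Pi_U=O\,\Pi_U\qquad\text{and}\qquad\wt(O)\le(4\lambda)^{n(U)}.
\end{align*}
\end{corollary}

\begin{proof}
If $X$ contains a cell $j$ with $B_m(j)\subseteq U$, then $\Phi_X\Pi_U=0$. Let $O$ be the sum of $O_X\Phi_X$ over the other sparse sets. These are subsets of a set of $n(U)$ cells, and $\wt(O_X\Phi_X)\le(3\lambda)^{|X|}$. Hence $\wt(O)\le(1+3\lambda)^{n(U)}$.
\end{proof}

\section{Schmidt rank of the terms in the expansion}\label{sec:schmidt}

Fix a region $A$ with $\partial A\ne\emptyset$. We write $\SR_A(O)$ for the least number of product operators, with respect to $A$ and its complement, that sum to $O$. This quantity is subadditive and submultiplicative. Moving one qudit across the cut changes it by a factor of at most $d^2$.

\begin{theorem}[\textbf{Schmidt rank of a word}]\label{thm:rank}
Let $b=\nu r$. There is a number $\Gamma_A$ with $\log\Gamma_A=O(|\partial A|\,f\log^2(df))$ such that every word $W$ of length $\ell$ satisfies
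\begin{align*}
\SR_A(W)\le2^\ell\,\Gamma_A.
\end{align*}
\end{theorem}

The proof adapts the interpolation argument of Ref.~\cite{AKLV13}, which was also used in Ref.~\cite{AAG19}. That argument needs many parallel cuts near the given one. For a region of arbitrary shape, we obtain them as level sets of a smoothed indicator function. Say that a set of sites is \emph{split} by a region if it meets both the region and its complement.

\begin{lemma}\label{lem:cuts}
For every integer $w\ge1$ there are regions $A_1,\ldots,A_w\subseteq\Lambda$ with $|A\triangle A_i|=O(w|\partial A|)$, such that a set of diameter at most $h$ is split by $A_i$ for at most $\lceil h/(3R)\rceil$ values of $i$.
\end{lemma}

\begin{proof}
Extend the indicator function of $A$ to a function $\iota$ on $\mathbb Z^D$ by repeated reflection in the hyperplanes $x_k=1/2$ and $x_k=L_k+1/2$. It has period $2L_k$ in direction $k$, and so it defines a function on a torus made of $2^D$ mirror copies of $\Lambda$. On this torus, $\iota$ changes value along exactly $2^D|\partial A|$ edges. Let $s=9DRw$ and define
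\begin{align*}
\bar\iota(x)=\frac{1}{s^D}\sum_{z\in\{0,\ldots,s-1\}^D}\iota(x+z),\qquad A_i=\Big\{x\in\Lambda:\bar\iota(x)\ge\frac13+\frac{i}{3w}\Big\}.
\end{align*}

Each shift $z$ consists of fewer than $s$ unit steps in each direction. By the triangle inequality, the sum of $|\iota(x+z)-\iota(x)|$ over the torus is at most $2^Ds|\partial A|$. Averaging over $z$ gives $\sum_{x\in\Lambda}|\bar\iota(x)-\iota(x)|\le2^Ds|\partial A|$. All thresholds lie in $[1/3,2/3]$, so each $x\in A\triangle A_i$ contributes at least $1/3$ to this sum. Therefore $|A\triangle A_i|\le3\cdot2^Ds|\partial A|$.

A unit step changes $\bar\iota$ by at most $1/s$. On a set of diameter at most $h$, it thus varies by at most $Dh/s=h/(9Rw)$. The set is split by $A_i$ only if the $i$th threshold lies in the interval $(\min\bar\iota,\max\bar\iota]$, with the extremes taken over the set. The thresholds have spacing $1/(3w)$, so this interval contains at most $\lceil h/(3R)\rceil$ of them.
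\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Set
\begin{align*}
c_2=1+(2m+2)\nu,\qquad\Gamma_0=(f+1)^3Vd^\chi,\qquad w=\lceil2c_2f\log\Gamma_0\rceil,
\end{align*}
and take the regions $A_1,\ldots,A_w$ from Lemma~\ref{lem:cuts}. Since $V\le f^2$, we have $w=O(f\log(df))$.

A ball has diameter at most $2R$, so it is split by at most one $A_i$. Define the support of a letter $u(H_B)$ to be the union of the balls of the sites of $B$. It has diameter at most $(2m+2)b$, so it is split by at most $(2m+2)b\le(c_2-1)f$ of the regions. If $\sigma_i$ is the number of letters of $W$ whose support is split by $A_i$, then
\begin{align}
\sum_{i=1}^w\sigma_i\le(c_2-1)f\ell. \label{eq:sigma}
\end{align}

Introduce complex variables $z_1,\ldots,z_w$. In every letter of $W$, replace $P_x$ by $z_iP_x$ whenever the ball of $x$ is split by $A_i$. This defines an operator-valued polynomial
\begin{align*}
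W(z)=\sum_\beta W_\beta\,z_1^{\beta_1}\cdots z_w^{\beta_w}
\end{align*}
of total degree at most $f\ell$, with $W=\sum_\beta W_\beta$. The sum has at most $n_1\EqDef(f\ell+1)^w$ terms.

Fix $\beta$ with $\sum_i\beta_i\le f\ell$. By \Eq{eq:sigma}, some index $i$ satisfies
\begin{align}
\beta_i+\sigma_i\le c_2f\ell/w. \label{eq:goodcut}
\end{align}
Apply discrete Fourier inversion in the variables other than $z_i$. This expresses $W_\beta$ as a linear combination of at most $n_1$ operators $W'$. Each $W'$ is the coefficient of $z_i^{\beta_i}$ in $W(z)$ after the other variables have been set to $(f\ell+1)$th roots of unity.

We bound $\SR_{A_i}(W')$. A letter whose support is not split by $A_i$ acts on one side of that cut and does not depend on $z_i$. Each of the other $\sigma_i$ letters is a polynomial of degree at most $f$ in an operator
\begin{align*}
H_{\mathrm{in}}+H_{\mathrm{out}}+z_iH_\times.
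\end{align*}
Here $H_{\mathrm{in}}$ acts on $A_i$, $H_{\mathrm{out}}$ acts on its complement, and $H_\times$ is a sum of at most $V$ projectors on at most $\chi$ qudits each. Thus $\SR_{A_i}(H_\times)\le Vd^\chi$. Since $H_{\mathrm{in}}$ and $H_{\mathrm{out}}$ commute, the coefficient of $z_i^t$ in this letter is a linear combination of the products
\begin{align*}
\big(H_{\mathrm{in}}^{a_0}H_{\mathrm{out}}^{a'_0}\big)H_\times\big(H_{\mathrm{in}}^{a_1}H_{\mathrm{out}}^{a'_1}\big)H_\times\cdots H_\times\big(H_{\mathrm{in}}^{a_t}H_{\mathrm{out}}^{a'_t}\big)
\end{align*}
with exponents in $\{0,\ldots,f\}$. Its Schmidt rank is therefore at most $(f+1)^{2t+2}(Vd^\chi)^t$. There are at most $(f+1)^{\sigma_i}$ ways to distribute the $\beta_i$ powers of $z_i$ among these letters. Using \Eq{eq:goodcut} and the choice of $w$, we obtain
\begin{align*}
\SR_{A_i}(W')\le(f+1)^{2\beta_i+3\sigma_i}(Vd^\chi)^{\beta_i}\le\Gamma_0^{\beta_i+\sigma_i}\le2^{\ell/2}.
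\end{align*}

Passing from $A_i$ to $A$ costs a factor $d^{2|A\triangle A_i|}$. Summing over $W'$ and $\beta$ gives
\begin{align*}
\SR_A(W)\le n_1^2\;2^{\ell/2}\,d^{O(w|\partial A|)}.
\end{align*}
To bound $n_1$, use $y^n\le n^ne^y$ with $y=(\ell+1)/3$ and $n=2w$. Since $e^{1/3}<\sqrt2$,
\begin{align*}
n_1^2\le f^{2w}(\ell+1)^{2w}\le(6fw)^{2w}e^{(\ell+1)/3}\le2\,(6fw)^{2w}\,2^{\ell/2}.
\end{align*}
The theorem follows with $\log\Gamma_A=O(w\log(fw)+w|\partial A|\log d)=O(|\partial A|f\log^2(df))$.
\end{proof}

\section{Proof of the area law}\label{sec:area}

For a vector $\psi$, not necessarily normalized, let $s_1\ge s_2\ge\cdots$ be its Schmidt coefficients with respect to $A$, and write $\|\psi\|_p^p\EqDef\sum_is_i^p$. This is the $p$th power of the Schatten quasi-norm of the coefficient matrix of $\psi$. For $0<p\le1$ it satisfies \cite{McCarthy67}
\begin{align}
\|\psi+\psi'\|_p^p\le\|\psi\|_p^p+\|\psi'\|_p^p. \label{eq:ptriangle}
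\end{align}

The next lemma is a variant of the bootstrapping argument of Ref.~\cite{ALV12}. Abrahamsen \cite{Abrahamsen20} earlier obtained a sharp dependence on the degeneracy in the usual AGSP setting.

\begin{lemma}\label{lem:entropy}
Let $0<p<1$. Suppose that $\|\Pi\phi\|_p^p\le Z$ for every unit vector $\phi$ that is a product across $A$ and its complement. Then every pure ground state satisfies
\begin{align*}
S_{p/2}(\rho_A)\le\log(2n_0+1)+\frac{\log Z}{1-p}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\mu>0$ be the minimum of the largest Schmidt coefficient $s_1(\psi)$ over unit vectors $\psi$ in the ground space. Let $\mathcal S$ be the convex hull of the vectors $\Pi\phi$, where $\phi$ ranges over unit product vectors. This is a compact subset of the ground space. For every unit ground state $\psi$,
\begin{align*}
\max_{\psi'\in\mathcal S}\mathrm{Re}\langle\psi|\psi'\rangle=\max_\phi\mathrm{Re}\langle\psi|\phi\rangle=s_1(\psi)\ge\mu.
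\end{align*}
By the separating hyperplane theorem, $\mathcal S$ contains the ball of radius $\mu$ in the ground space.

The ground space has real dimension $2n_0$. By Carath\'eodory's theorem, for every unit ground state $\psi$ there is a convex combination $\mu\psi=\sum_{a=1}^{2n_0+1}t_a\Pi\phi_a$ with unit product vectors $\phi_a$. \Eq{eq:ptriangle} and concavity give
\begin{align}
\|\psi\|_p^p\le\mu^{-p}Z\sum_at_a^p\le\mu^{-p}Z',\qquad Z'\EqDef(2n_0+1)^{1-p}Z. \label{eq:boot}
\end{align}
A ground state with $s_1=\mu$ satisfies $1=\sum_is_i^2\le\mu^{2-p}\sum_is_i^p$. Applying \Eq{eq:boot} to that state yields $\mu^{-(2-2p)}\le Z'$. Substituting back into \Eq{eq:boot}, we find that every unit ground state satisfies
\begin{align*}
S_{p/2}(\rho_A)=\frac{2}{2-p}\log\|\psi\|_p^p\le\frac{2}{2-p}\Big(1+\frac{p}{2-2p}\Big)\log Z'=\frac{\log Z'}{1-p}.
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
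If $\partial A=\emptyset$, then $A$ is empty or all of $\Lambda$, and the entropy is zero. Otherwise choose
\begin{align*}
p=\alpha/2,\qquad b=\nu r.
\end{align*}
Then $r=O(\xi)$, so every patch has sides $O(\xi)$. Since the gap is used only for patches, this accounts for the last sentence of the theorem. By \Eq{eq:f},
\begin{align}
V=O(v),\qquad f=O(\xi\sqrt v),\qquad\log(df)=O(\log(d\xi)). \label{eq:sizes}
\end{align}

Let $U$ be the set of sites whose balls are not split by $A$. Every term of $H_U$ acts on one side of the cut, so $\Pi_U$ is a tensor product of a projector on $A$ and a projector on its complement. A split ball is connected and therefore contains an edge of $\partial A$. Each edge lies in at most $\chi$ balls, so $|\Lambda\setminus U|\le\chi|\partial A|$. Each site lies in $B_m(j)$ for at most $\nu$ cells $j$, so $n(U)\le\nu\chi|\partial A|$.

Let $\phi$ be a unit product vector. Then $\phi'=\Pi_U\phi$ is a product vector of norm at most $1$, and $\Pi\phi'=\Pi\phi$. For any $T$, Corollary~\ref{cor:repair} gives $K^T\phi'=O\phi'$ with $\wt(O)\le(4\lambda)^{n(U)}$. Consider a decomposition $O=\sum_aW_a$ into words, of finite cost. The vector $W_a\phi'$ has at most $\SR_A(W_a)$ nonzero Schmidt coefficients, each at most $\|W_a\|$. By \Eq{eq:ptriangle} and Theorem~\ref{thm:rank},
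\begin{align*}
\|K^T\phi'\|_p^p\le\sum_a\SR_A(W_a)\,\|W_a\|^p\le\Gamma_A\sum_a2^{\ell_a}\|W_a\|^p.
\end{align*}
Take the infimum over decompositions, and then let $T\to\infty$. The function $\|\cdot\|_p^p$ is continuous, so \Eq{eq:limit} gives
\begin{align*}
\|\Pi\phi\|_p^p\le Z\EqDef\Gamma_A\,(4\lambda)^{\nu\chi|\partial A|}.
\end{align*}
By Theorem~\ref{thm:rank} and \Eq{eq:sizes}, $\log Z=O(|\partial A|\,\xi\sqrt v\log^2(d\xi))$. Since $p\le1/2$, monotonicity of the R\'enyi entropies and Lemma~\ref{lem:entropy} give
\begin{align*}
S_\alpha(\rho_A)\le S_{p/2}(\rho_A)\le\log n_0+2+2\log Z,
\end{align*}
which implies \Eq{eq:main}.
\end{proof}

\section{Polynomial approximation of the ground space}\label{sec:degree}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Take $p=1$, so that $r=O(\gamma^{-1/2})$, and leave $b\ge\nu r$ free for now. Choose $T$ with $\|K^T-\Pi\|\le\delta/2$. Corollary~\ref{cor:repair} with $U=\emptyset$ provides a decomposition into words with
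\begin{align*}
K^T=\sum_aW_a,\qquad\sum_a2^{\ell_a}\|W_a\|\le2(4\lambda)^{|\cC|}.
\end{align*}
Discard the words whose length exceeds $\ell_0\EqDef|\cC|\log(4\lambda)+\log(4/\delta)$. Their norms sum to at most $\delta/2$. Each remaining word is a polynomial in $\{P_x\}$ of degree at most $f\ell_0$. Such polynomials form a finite-dimensional, and hence closed, space of operators. The remaining sum is therefore a polynomial of degree at most $f\ell_0$, and it is within $\delta$ of $\Pi$.

Let $v_b=\prod_k\min\{L_k,b\}$. Then $f=O(\sqrt{v_b/\gamma})$ and $|\cC|\le2^DN/v_b$. Choose the smallest $b\ge\nu r$ with $v_b\ge N/\log(1/\delta)$. It exists because $v_b=N$ for large $b$. With this choice $\ell_0=O(\log(1/\delta))$, so the degree is $O(\sqrt{v_b/\gamma}\,\log(1/\delta))$.

If $b=\nu r$, then $v_b=O(\gamma^{-D/2})$. Otherwise, minimality gives $v_b\le2^Dv_{b-1}<2^DN/\log(1/\delta)$. These two cases give the two terms in the theorem.
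\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:light}}\label{app:light}

We use the light cone argument of Refs.~\cite{AALV09,GH16}, together with the following form of the detectability lemma.

\begin{fact}[\textbf{Detectability lemma}, Lemma 2 and Corollary 3 of Ref.~\cite{AAV16}]\label{fact:DL}
Consider a finite family of projectors, each commuting with all but at most $g$ of the others. Suppose that their sum has no eigenvalue in $(0,\gamma)$. Let $\DL$ be the product of the complementary projectors, in any order. Then $\|\DL\,\psi\|^2\le(1+\gamma/g^2)^{-1}$ for every unit vector $\psi$ orthogonal to the kernel of the sum.
\end{fact}

Group the sites of $B$ by their coordinates modulo $2R+1$. There are at most $\chi$ groups, and sites in the same group have disjoint balls. Let $\DL=\prod_{x\in B}(\id-P_x)$, ordered group by group, so that it consists of at most $\chi$ layers of commuting factors.

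Set $\eta=\gamma/(g^2+1)$ and $k_0=r/(4R\chi)$, which is an integer. The operator $\id-\DL^\dagger\DL$ vanishes on the range of $\Pi_B$. By Fact~\ref{fact:DL}, its spectrum on the orthogonal complement lies in $[\eta,1]$. Define
\begin{align*}
\widetilde\Pi\EqDef\Step_{k_0,\eta}(\id-\DL^\dagger\DL)=\sum_{t=0}^{k_0}a_t(\DL^\dagger\DL)^t,\qquad\text{where}\quad\sum_ta_t=1.
\end{align*}
Fact~\ref{fact:step} and \Eq{eq:r} give
\begin{align}
\|\widetilde\Pi-\Pi_B\|\le2e^{-2k_0\sqrt\eta}\le\epsilon. \label{eq:tilde}
\end{align}

Fix $U$ and $t\le k_0$. The operator $(\DL^\dagger\DL)^t$ has at most $2\chi k_0$ layers, which we number from the right. Call a factor $\id-P_x$ in layer $n$ \emph{inner} if $\dist(x,B\setminus U)\le2R(n-1)$, and \emph{outer} otherwise. An outer factor has $x\in U$. Its site is more than $2R$ away from the site of every inner factor in a lower layer, so it commutes with those factors. Working layer by layer from the right, we can therefore absorb all outer factors into $\Pi_U$. This gives
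\begin{align*}
(\DL^\dagger\DL)^t\,\Pi_U=W_t\,\Pi_U,
\end{align*}
where $W_t$ is a possibly empty product of factors $\id-P_x$ with $x\in B$ and $\dist(x,B\setminus U)\le r-2R$.

For part (a), let $x'\in U^-$. Then $x'\in U$ and $\dist(x',B\setminus U)>r$. Thus $P_{x'}$ commutes with $W_t$, and $P_{x'}W_t\Pi_U=0$. It follows that $(\id-\Pi_{U^-})\widetilde\Pi\,\Pi_U=0$, and \Eq{eq:tilde} gives the claim.

For part (b), we have $B\setminus U=U'\setminus U$. Every site that occurs in $W_t$ is within distance $r$ of this set. It is therefore not in $U\setminus U'$, and so it lies in $U'$. Hence $\Pi_{U'}W_t=\Pi_{U'}$ for all $t$, which gives $\Pi_{U'}\widetilde\Pi\,\Pi_U=\Pi_{U'}\Pi_U$. Since $\Pi_{U'}\Pi_B\Pi_U=\Pi_B$, the claim again follows from \Eq{eq:tilde}. \qed

\end{document}
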